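\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\HH}{\mathbb{H}^4}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\area}{\operatorname{area}}

\begin{document}
\title[An adjunction inequality on hyperbolic 4-manifolds]{An adjunction inequality on hyperbolic 4-manifolds and the Gromov--Lawson--Thurston conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a smoothly embedded, incompressible, closed oriented surface of genus $g\geqslant1$ in a complete oriented hyperbolic $4$-manifold has self-intersection number at most $2g-2$ in absolute value. Neither geometric finiteness nor the non-vanishing of a Seiberg--Witten invariant is assumed. In particular, the Euler number of a plane bundle carrying a complete hyperbolic metric satisfies the bound conjectured by Gromov, Lawson and Thurston. The inequality is imported from Stein domains along the leaves of a measured foliation.
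\end{abstract}

\maketitle

\section{Introduction}

The adjunction inequality is the principal restriction that Seiberg--Witten theory places on surfaces in a $4$-manifold. It requires a non-vanishing invariant, and so it seems unavailable in hyperbolic geometry. LeBrun~\cite{LeB} conjectured that the invariants of closed hyperbolic $4$-manifolds vanish, and Agol and Lin~\cite{AL} gave examples where they do; for recent work in the other direction see~\cite{LinM}. Kordyukov, Lejmi and Weber~\cite{KLW} developed Seiberg--Witten theory on foliated manifolds in the hope of reaching this question.

An inequality of exactly the adjunction type had nevertheless been predicted for hyperbolic manifolds. Gromov, Lawson and Thurston~\cite{GLT}, Kuiper~\cite{Kui} and Kapovich~\cite{Kap1} discovered that non-trivial plane bundles over a closed surface of genus $g$ can carry complete hyperbolic metrics. It was conjectured in~\cite{GLT} that the Euler number of such a bundle satisfies
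\[
|e|\leqslant 2g-2 .
\]
Anan'in and Chiovetto~\cite{AC} found examples with $|e|=\frac35(2g-2)$. The best general upper bound that we have found in the literature is due to Kapovich~\cite{Kap2} and is doubly exponential in $g$; see~\cite{AC,Ho} for accounts of the problem.

This article proves the conjectured inequality for all complete hyperbolic metrics, including geometrically infinite ones. The main result, Theorem~\ref{main}, is more general. It gives $|S\cdot S|\leqslant 2g-2$ for every embedded incompressible surface $S$ of genus $g\geqslant1$ in every complete hyperbolic $4$-manifold $N$, and for many compressible surfaces as well.

The gauge theory does not take place on $N$. We construct auxiliary finite-volume hyperbolic manifolds $M$ which become Stein when a surface $D$ of arbitrarily small relative area is removed. Our starting point is Martelli's description~\cite{Mar} of a hyperbolic manifold as a complement of tori in a product of surfaces. Since $M$ and $N$ have the same universal cover, there is a measured foliation whose leaves cover both. Following an idea of Bowen~\cite{Bow}, we close up its leaves approximately, and so immerse a thick neighbourhood of most of a covering of $S$ into $M$. The Stein handles pull back to this neighbourhood. No convexity of the neighbourhood is needed, which is why the limit set of $N$ plays no role.

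The article is organized as follows. Section~\ref{stein} recalls the adjunction inequality for Stein domains and gives a local form of it. In Section~\ref{discs} we show that exteriors of certain discs in a product of surfaces are Stein, and in Section~\ref{thin} we deduce the existence of $M$ and $D$. Section~\ref{foliation} constructs the approximate leaves. We prove the inequality in Section~\ref{proof} and turn to its consequences in Section~\ref{applications}.

\section{Stein domains}\label{stein}

All manifolds are oriented. In dimensions at most four we pass freely between the smooth and piecewise linear categories, and we smooth locally flat surfaces without comment.

By a \emph{Stein domain} we mean a compact $4$-manifold built from $0$-handles and $1$-handles by attaching $2$-handles along a Legendrian link, with framings one less than the contact framings. Its boundary carries a contact structure $\xi$. Such a manifold has a Stein structure~\cite{Gom}. Every $4$-dimensional Liouville domain whose Liouville field is gradient-like for a Morse function is of this form~\cite{CE}. Our only input from Seiberg--Witten theory is the following result~\cite{LM,AM}; see~\cite[Theorem 11.4.7]{GS}.

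\begin{thm}\label{adjunction}
A closed connected embedded surface $\Sigma$ in a Stein domain which is non-zero in homology satisfies $\Sigma\cdot\Sigma+\chi(\Sigma)\leqslant0$.
\end{thm}

For a properly embedded surface with Legendrian boundary, we compute $\Sigma\cdot\Sigma$ with the contact framing. The inequality then has a local form.

\begin{prop}\label{local}
Let $V$ be a Stein domain with a Riemannian metric. There is $r_V>0$ with the following property. Let $f\colon U\to V$ be an orientation-preserving local diffeomorphism with $f^{-1}(\partial V)=\partial U$. Let $\Sigma\subset U$ be a compact properly embedded surface without closed components, whose boundary is Legendrian for $f^*\xi$. Suppose that, for every $x\in\Sigma$, all paths of length at most $r_V$ starting at $f(x)$ lift to paths starting at $x$. Then $\Sigma\cdot\Sigma+\chi(\Sigma)\leqslant0$.
\end{prop}

\begin{proof}
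The handles of $V$ are balls. For large $r_V$, every handle through $f(x)$ therefore lifts to a ball through $x$, and the lift extends over the handles of lower index to which it is attached, directly or through a $1$-handle. Let $W\subset U$ be the union of all these lifts. They are attached to each other as they are in $V$. In particular the $2$-handles of $W$ are attached along disjoint Legendrian knots with the required framings. Hence $W$ is a Stein domain. It contains a neighbourhood of $\Sigma$, and its contact structure is $f^*\xi$ near $\partial\Sigma$.

Attach further $2$-handles of the same kind along the components of $\partial\Sigma$, and cap off $\Sigma$ with their cores. Each core lowers the self-intersection number by one and raises the Euler characteristic by one. Every component of the closed surface runs exactly once over some new handle, so Theorem~\ref{adjunction} applies to it.
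\end{proof}

We shall also need to make a link Legendrian at a controlled cost.

\begin{lem}\label{legendrian}
Let $Y$ be a triangulated contact $3$-manifold. For each tetrahedron $\theta$ and each $m\geqslant0$ there is a constant $c(\theta,m)$, depending only on $m$ and the contact structure near $\theta$, with $c(\theta,0)=0$ and the following property. Let $L$ be a polygonal link in general position, framed by a close polygonal copy $L'$. Let $m_\theta$ be the number of segments of $L\cup L'$ in $\theta$. Then $L$ is isotopic, within the tetrahedra it meets and away from the $1$-skeleton, to a Legendrian link whose contact framing differs from the given one by at most $\sum_\theta c(\theta,m_\theta)$ twists.
\end{lem}

\begin{proof}
On each face fix an infinite sequence of disjoint short Legendrian arcs crossing it, with their contact framings. If $L$ crosses the face $k$ times, move these crossings to the first $k$ arcs. This inserts a framed braid on either side of the face, and the braid can be chosen with a number of segments bounded in terms of $k$. Each $\theta$ now contains a framed tangle with standard ends and a number of segments bounded in terms of $m_\theta$. There are finitely many such tangles up to isotopy fixing the ends. Choose a Legendrian representative of each, and let $c(\theta,m_\theta)$ be the largest resulting difference of framings.
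\end{proof}

\section{Exteriors of product discs}\label{discs}

Let $A$ and $B$ be compact connected surfaces with boundary. Consider finitely many pairs of properly embedded arcs $\alpha_j\subset A$, $\beta_j\subset B$ such that the discs $\alpha_j\times\beta_j$ are pairwise disjoint. Two arcs in the same surface are assumed to be equal or transverse. Let $V$ be the exterior of these discs in $A\times B$.

A boundary circle of $A$ or $B$ is \emph{free} if it meets none of the arcs. A \emph{meridian} is a circle in $\partial V$ of the form $a\times\{w\}$ or $\{x\}\times b$, where $a$ and $b$ are boundary circles. Meridians come in finitely many connected families. A neighbouring member of the family defines the \emph{product framing}. We assume:
\begin{enumerate}
\item[(a)] each of $A$ and $B$ has at least two free circles;
\item[(b)] within its family, each meridian $a\times\{w\}$ can be moved until $w$ lies on a free circle, and likewise each $\{x\}\times b$ until $x$ does;
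\item[(c)] $A$ can be cut into discs along disjoint proper arcs which are transverse to the $\alpha_j$ and form no bigons with them.
\end{enumerate}
Thicken the cutting arcs to bands, so that $A$ is a union of discs $\Delta$ and bands $Q$.

\begin{lem}\label{pieces}
The manifold $V$ is diffeomorphic to a union
\[
V'=\bigcup_\Delta\Delta\times\Phi_\Delta\ \cup\ \bigcup_Q Q\times\Phi_Q ,
\]
where $\Phi_\Delta,\Phi_Q$ are compact connected surfaces and each end of a band is glued by an embedding $\Phi_Q\to\Phi_\Delta$, with the following properties.
\begin{enumerate}
\item All these surfaces contain a collar of the free circles of $B$. On this collar the embeddings and the diffeomorphism are the identity.
\item The other boundary circles of $\Phi_Q$ go to the interior of $\Phi_\Delta$, and every component of $\Phi_\Delta\setminus\Phi_Q$ contains a boundary circle of $\Phi_\Delta$.
\item Let $x\in\Delta$ lie on a free circle of $A$, and let $\delta\subset B$ be parallel to a boundary circle. Then $\{x\}\times\delta$ becomes a separating curve in $\{x\}\times\Phi_\Delta$ with boundary circles on both sides.
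\end{enumerate}
\end{lem}

\begin{proof}
We tilt each disc so that it becomes a graph over a thin strip in $A$, and then extend the graph over all the pieces visited by the strip.

Take one copy of a disc or band for each passage of $\alpha_j$ through it, and glue these copies in order. The result is a disc $A_j$, immersed in $A$ and divided in two by $\alpha_j$. Let $u_j\colon A_j\to[-2,2]$ be a coordinate across a thin strip around $\alpha_j$, equal to $\pm2$ on the two sides of the strip. Let $s_j\colon A_j\to\mathbb R$ be equal to $k$ on the $k$-th band. On the disc between the bands $k$ and $k+1$, let it take values in $[k,k+1]$, with the extreme values only on the attaching sides. This is possible by (c). Distinct points of $A_j$ over the same point of $A$ have distinct values of $s_j$.

Attach an outer collar to $B$, obtaining $B^+$. Near each $\beta_j$ choose a thin embedded strip $\beta_j(s,u)$ in $B^+$, where $s$ ranges over a neighbourhood of the image of $s_j$ and $|u|\leqslant3$. The strip is to lie in $B$ exactly for $|u|\leqslant1$. We take two strips to be disjoint unless the corresponding arcs cross, in which case they meet only in the interior of $B$. Put
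\[
L_j=\{(x,\beta_j(s_j(x),u_j(x)))\mid x\in A_j\}\subset A\times B^+ .
\]
These discs are embedded. They are also disjoint: a common point of $L_j$ and $L_k$ would force $\beta_j$ to cross $\beta_k$ and the thin strips around $\alpha_j$ and $\alpha_k$ to meet. The parts $L_j\cap(A\times B)$ lie over the thin strips and are simultaneously isotopic to the discs $\alpha_j\times\beta_j$.

For small $t>0$, enlarge $A\times B$ by the disjoint blocks
\[
\{(x,\beta_j(s,u))\mid x\in A_j,\ |s-s_j(x)|\leqslant t,\ 1\leqslant\pm u\leqslant3\}.
\]
Each block is a $4$-ball attached along a $3$-ball. It meets $L_j$ in the graph of $u_j$ over one half of $A_j$. This is a standard disc in the block, and it meets the attaching $3$-ball in a standard arc. Adding the blocks therefore does not change the pair up to diffeomorphism. So $V$ is diffeomorphic to the exterior of the $L_j$ in the enlarged manifold, by a map which is the identity away from the discs and the blocks.

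Over each disc $\Delta$, this exterior is a fibre bundle. Its fibre is $B$, with two small rectangles attached and one hole made for each passage of an arc $\alpha_j$ through $\Delta$. The same is true over each band. At an end of a band, the fibre of the band is obtained from that of the disc by deleting the rectangles belonging to the passages which do not cross this end. The holes of those passages lie in the deleted rectangles. Trivialize the bundles, keeping the given product structure near the free circles of $B$. Finally, remove from each $\Phi_Q$ a collar of its other boundary circles, which does not change the union up to diffeomorphism. Properties (1)--(3) follow, using (a) for the last one.
\end{proof}

The next argument adapts the construction of Thurston and Winkelnkemper~\cite{TW}. Gluings of this kind are treated in general by Avdek~\cite{Avd}.

\begin{prop}\label{exterior}
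Under the assumptions \textup{(a)--(c)}, $V$ is a Stein domain. Its contact structure can be chosen so that one meridian of each family is Legendrian, with contact framing equal to the product framing.
\end{prop}

\begin{proof}
We first move the link of meridians. Assign to each family a free circle as in (b), called its \emph{exit}. Fix distinct free circles $a_1,a_2$ of $A$ and $b_1,b_2$ of $B$. Over a free circle there is only one family, and every exit is available. For a free circle $a$ we choose $b_1$ if $a=a_1$, and $b_2$ otherwise. For a free circle $b$ we choose $a_1$ if $b=b_2$, and $a_2$ otherwise. Then no two circles are exits of one another.

Slide each meridian $\{x\}\times b$ until $x$ is on its exit, and push it to a curve $\{x\}\times\delta$ with $\delta$ parallel to $b$. We take the points $x$ to be distinct and outside the bands. Next slide each $a\times\{w\}$ until $w$ is on its exit. It need not cross the curves $\{x\}\times\delta$ with $x\in a$, because these are parallel to circles other than that exit. Push it to a curve $\gamma\times\{w\}$ with $\gamma$ parallel to $a$, taking the points $w$ to be distinct. This is an isotopy of framed links.

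We now construct a Liouville form on the manifold $V'$ of Lemma~\ref{pieces}. A compact connected surface with boundary has a Liouville form with gradient-like Liouville field and any prescribed positive periods on its boundary circles. Indeed, the periods can be adjusted by moving each circle along the Liouville flow. Choose such forms $\eta_Q$ on $\Phi_Q$ and $\eta_\Delta$ on $\Phi_\Delta$, all equal near the free circles. Take the periods of $\eta_\Delta$ on the remaining circles to be large. By property (2) and Stokes' theorem, each $\eta_Q$ then extends to a Liouville form on the adjacent $\Phi_\Delta$ which agrees with $\eta_\Delta$ near the boundary.

On $A$ choose a Liouville form $\lambda$ whose field $Z_A$ is gradient-like, with one source in each disc and one saddle in each band, and which points out of each disc along its boundary. Let $\eta$ be $\eta_Q$ over each band. Over $\Delta$, let it be a convex combination of $\eta_\Delta$ and the extended forms $\eta_Q$, with coefficients depending on the base point. We arrange that $\eta=\eta_\Delta$ near the source and near the points $x$ above, and that $\eta$ is the extension of $\eta_Q$ near an end of $Q$. Put
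\[
\Lambda=\lambda+\varepsilon\eta .
\]
For small $\varepsilon>0$ the form $d\Lambda$ is symplectic. Its Liouville field $Z$ projects to $Z_A+O(\varepsilon)$. Where $\eta$ does not depend on the base point, $Z$ is the sum of $Z_A$ and the Liouville field of the fibre.

It follows that $Z$ points outwards along every boundary face of $V'$. These faces lie over $\partial A$, or in the boundaries of the fibres, or are the steps $\Phi_\Delta\setminus\Phi_Q$ over the ends of the bands. We round the corners transversally to $Z$. To obtain a Lyapunov function, take one for $Z_A$ and add a small multiple of one for the fibre, cut off near each zero of $Z_A$. Hence $V'$ is a Stein domain.

Finally, let $\delta$ be a separating curve in a Liouville surface, with boundary circles on both sides. By Stokes' theorem, the period of $\delta$ takes opposite signs when one side or the other is shrunk to very small area. So $\delta$ is isotopic to a curve of period zero. The backward Liouville flow then makes the restriction of the form to this curve arbitrarily small. Apply this to the curves $\delta\subset\Phi_\Delta$ and $\gamma\subset A$, in the disjoint surfaces $\{x\}\times\Phi_\Delta$ and $A\times\{w\}$. Near these surfaces the contact form is $\lambda+\varepsilon\eta$, with $\eta$ independent of the base point. A small variation of $x$, respectively $w$, along the curve makes it Legendrian. The direction of this variation is transverse to $\xi$, so the contact framing is the product framing. An ambient isotopy of $\partial V$ completes the proof.
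\end{proof}

\section{Hyperbolic manifolds with a thin divisor}\label{thin}

A subset of a cusp is \emph{vertical} if it is a union of geodesic rays going out of the cusp.

\begin{prop}\label{model}
For every $\delta>0$ there are a finite-volume hyperbolic $4$-manifold $M$ and a properly immersed surface $D\subset M$ with the following properties.
\begin{enumerate}
\item $D$ is a finite union of geodesic polygons, it is vertical far out in the cusps, and $\area(D)\leqslant\delta\vol(M)$.
\item The manifold $V$ obtained by truncating the cusps and removing a regular neighbourhood of $D$ is a Stein domain.
\item Let $E$ be a finite set of embedded points of $D$. After an isotopy of $\xi$ supported away from the cusp sections, the normal circles of $D$ over $E$ are Legendrian, with contact framing equal to the product framing.
\end{enumerate}
\end{prop}

\begin{proof}
Let $P\subset\HH$ be the right-angled polytope with ten facets~\cite{PV}. Its facets are indexed by the $2$-element subsets of $\mathbb Z/5$. For each $i$, the four subsets containing $i$ meet at a finite vertex. The six subsets not containing $i$ meet at an ideal vertex, whose link is a cube with complementary subsets as opposite faces.

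Let $\Pi$ and $\Pi'$ be regular right-angled hyperbolic pentagons. Label their sides $a_i$ and $b_i$, so that $a_i$ meets $a_{i\pm1}$ and $b_i$ meets $b_{i\pm2}$. The five squares $a_i\times b_i$ of $\Pi\times\Pi'$ are disjoint. Truncating them gives a simple polytope combinatorially equivalent to $P$ truncated at its ideal vertices, under the correspondence
\[
a_i\times\Pi'\leftrightarrow\{i-2,i+2\},\qquad \Pi\times b_i\leftrightarrow\{i-1,i+1\}.
\]
Indeed, the $i$-th new facet is a cube with opposite pairs $(a_i,b_i)$, $(a_{i-1},a_{i+1})$ and $(b_{i-2},b_{i+2})$. The five surviving vertices lie on the facets $a_i,a_{i+1},b_{i+2},b_{i+4}$, whose subsets all contain $i-2$. This is the relation between $P$ and $\mathbb H^2\times\mathbb H^2$ behind Martelli's examples~\cite{Mar}. We fix a face-preserving identification of $P$ with the complement of the five squares. We take it to be piecewise linear in projective models on the truncated polytopes, and conical near the ideal vertices.

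Let $\hat A$ and $\hat B$ be closed surfaces given by finite-index subgroups of the commutator subgroups of the two pentagon reflection groups. They are tiled by $|\hat A|$ and $|\hat B|$ pentagons. The sides labelled $i$ form a family of disjoint simple closed geodesics in each surface. The products of a geodesic in $\hat A$ and a geodesic in $\hat B$ with the same label are disjoint tori. Their complement $M$ in $\hat A\times\hat B$ is tiled by $|\hat A||\hat B|$ copies of $P$, and is therefore hyperbolic of finite volume.

In each surface, mark the midpoint of one side on each of these geodesics. For each $i$, mark also the centre of a pentagon in every component of the complement of the $i$-th family, and mark at least two centres in all. By residual finiteness we can make the systoles of $\hat A$ and $\hat B$ arbitrarily large. The number of geodesics, and hence of marked points, is then an arbitrarily small fraction of the number of pentagons. Let $D$ be the part in $M$ of the union of the surfaces $\{p\}\times\hat B$ and $\hat A\times\{p'\}$, for marked points $p$ and $p'$. It is made of copies of finitely many fixed surfaces in $P$. The number of copies is an arbitrarily small fraction of $|\hat A||\hat B|$, which proves (1).

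Remove small discs around the marked points to obtain $A$ and $B$. Each geodesic becomes an arc and each torus a product disc, and $V$ is the exterior of these discs. The normal circles of $D$ are the meridians. The marked centres give (a) and (b). For (c), use the Delaunay decomposition of $\hat A$ into convex polygons with vertices at the marked points. If an edge runs along one of our geodesics, push it slightly to one side. Proposition~\ref{exterior} now gives (2), together with one Legendrian meridian in each family. Its Legendrian push-offs are isotopic to neighbouring meridians, and these can be slid along $D$ to the points of $E$. This proves (3).
\end{proof}

\section{Approximate leaves}\label{foliation}

Let $G$ be the group of orientation-preserving isometries of $\HH$. Write $M=\Gamma\backslash\HH$, and give $X=\Gamma\backslash G$ its invariant probability measure $m$. Each $y\in X$ defines a local isometry $x\mapsto yx$ from $\HH$ to $M$.

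Let $F<G$ be discrete and torsion-free. The quotient of $X\times\HH$ by the relation $(y\gamma,x)\sim(y,\gamma x)$, $\gamma\in F$, carries a foliation with transverse invariant measure $m$. Its leaves cover both $M$ and $F\backslash\HH$. In general no leaf is a finite covering of $F\backslash\HH$, but for free $F$ one can come close. The argument is the one used by Bowen~\cite{Bow} to perturb free groups into lattices, and we give the version we need.

A finite right $F$-set $\Omega$ defines a covering $N_\Omega$ of $F\backslash\HH$ of degree $d=|\Omega|$, with points $[\omega\gamma,x]=[\omega,\gamma x]$.

\begin{prop}\label{leaves}
Let $F<G$ be a finitely generated discrete free group, let $K\subset\HH$ be a closed ball and let $\varepsilon>0$. There exist
\begin{itemize}
\item a finite $F$-set $\Omega$ and a subset $\Omega_0$ with $|\Omega_0|\geqslant(1-\varepsilon)d$,
\item disjoint sets $X_\omega\subset X$ of measure $1/(2d)$, for $\omega\in\Omega_0$,
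\item a smooth map $f\colon U\to M$, where $U=\{[\omega,x]\mid\omega\in\Omega_0,\ x\in\operatorname{int}K\}\subset N_\Omega$,
\end{itemize}
such that $x\mapsto f[\omega,x]$ is $\varepsilon$-close in the $C^1$ sense to $x\mapsto yx$, for all $\omega\in\Omega_0$ and $y\in X_\omega$.
\end{prop}

\begin{proof}
Choose a smooth compactly supported function $\rho\geqslant0$ with $\sum_\gamma\rho(\gamma^{-1}x)=1$ near $FK$. Fix a basis of $F$. Choose $\ell$ so that $\gamma$ has word length at most $\ell$ whenever $\gamma(K\cup\operatorname{supp}\rho)$ meets $K$.

Partition $X$ into a set $X_0$ of small positive measure and sets $X_1,\dots,X_q$ of small diameter and positive measure. For each basis element $s$, the numbers $m^s_{ij}=m(X_is\cap X_j)$ and $m_i=m(X_i)$ satisfy
\[
\sum_j m^s_{ij}=m_i=\sum_j m^s_{ji},\qquad\sum_im_i=1 .
\]
These equations have integer coefficients. They therefore have a nearby non-negative rational solution with the same zeros. Clearing denominators gives a finite set $\Omega$ whose elements have types $0,\dots,q$, and a permutation of $\Omega$ for each $s$, such that:
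\begin{itemize}
\item at most $2m(X_i)d$ elements have type $i$;
\item if $\omega$ has type $i$ and $\omega s$ has type $j$, then $X_is$ meets $X_j$.
\end{itemize}
Since $F$ is free, these permutations define an action.

Let $\Omega_0$ consist of the $\omega$ such that no $\omega\gamma$ with $|\gamma|\leqslant\ell$ has type $0$. If $m(X_0)$ is small, then $|\Omega_0|\geqslant(1-\varepsilon)d$. For $\omega$ of type $i\neq0$, choose disjoint subsets $X_\omega\subset X_i$ of measure $1/(2d)$, and points $y_\omega\in X_\omega$. Whenever $\omega$ and $\omega s$ have non-zero types, fix $u_{\omega,s}\in G$ close to the identity with $y_{\omega s}=y_\omega s\,u_{\omega,s}$.

For $\omega\in\Omega_0$, lift $y_\omega$ to $g_1\in G$. The rule $g_{\gamma s}=g_\gamma s\,u_{\omega\gamma,s}$ defines $g_\gamma$ for all $|\gamma|\leqslant\ell$, because the Cayley graph is a tree. Let $f[\omega,x]$ be the image in $M$ of the barycentre of the points $g_\gamma\gamma^{-1}x$ with weights $\rho(\gamma^{-1}x)$. Here the barycentre is the normalized weighted sum in the hyperboloid model. Changing the lift, or the representative of $[\omega,x]$, moves all these points by one element of $\Gamma$. So $f$ is well defined. If the partition is fine, every $g_\gamma\gamma^{-1}$ is close to $g_1$, which gives the $C^1$ estimate.
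\end{proof}

\section{The adjunction inequality}\label{proof}

Throughout this section, $S$ is a closed connected surface of genus $g\geqslant1$, smoothly embedded in a complete hyperbolic $4$-manifold $N$. We suppose that the image $H$ of $\pi_1(S)$ in $\pi_1(N)$ has a locally free normal subgroup $H_0$ with $H/H_0$ amenable.

Passing to a covering and reversing the orientation if necessary, we may assume that $N=H\backslash\HH$ and $S\cdot S\geqslant0$. If $H/H_0$ is finite, then $H$ is virtually free, so $H_2(N;\mathbb Q)=0$ and $S\cdot S=0$. We therefore assume that $H/H_0$ is infinite. Our aim is to prove that
\[
\mu:=S\cdot S+\chi(S)\leqslant0 .
\]
The letter $C$ denotes constants depending only on $S\subset N$.

\subsection{Local contributions}

After a small isotopy, $S$ is a locally flat union of small geodesic triangles with vertices in general position. We group the triangles into \emph{cells} of diameter less than $1/2$, namely the dual cells of a coarser triangulation. Three cells meet at each corner, so every union of cells is a surface.

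Choose a generic tangent vector of $N$ at each vertex, and displace the vertices by $t$ times these vectors. For small $t>0$, the displaced surface meets $S$ transversally, and only in pairs of triangles with a common vertex. Which pairs meet, and with what sign, is decided by the leading coefficients in $t$ of finitely many determinants. Hence there is $\kappa_0>0$ such that these data do not change if the vertices and vectors are moved by less than $\kappa_0$. We take $\kappa_0$ so small that such a move also preserves embeddedness and local flatness.

For a cell $\sigma$ with $k$ neighbouring cells, let $\mu(\sigma)$ be $1-k/6$ plus the signed number of intersection points lying in $\sigma$. Then
\begin{equation}\label{sum}
\sum_\sigma\mu(\sigma)=\mu .
\end{equation}
We use the same notation for lifts of cells to coverings.

\subsection{Preparation of the auxiliary manifold}\label{preparation}

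Fix $\delta>0$, and take $M$ and $D$ from Proposition~\ref{model}. Choose disjoint cusp neighbourhoods in which $D$ is vertical. Define the \emph{height} $h\geqslant1$ by letting $\log h$ be the distance to their complement. Then
\begin{equation}\label{tail}
\vol\{h\geqslant t\}\leqslant t^{-3}\vol(M)\qquad(t>1).
\end{equation}
Fix a large number $T$. The letter $C_M$ denotes constants that may also depend on $M$ and $D$, but not on $T$. The letter $C_T$ denotes constants that may depend on everything chosen in this subsection.

Let $\tau\subset\HH$ be a lift of a triangle of $S$. By the kinematic formula~\cite{How}, there is a universal constant $c$ such that
\[
\int_X\#(y\tau\cap D)\,dm(y)=c\,\frac{\area(\tau)\area(D)}{\vol(M)}\leqslant C\delta .
\]
For $y\tau$ meeting $\{h\leqslant2T\}$, let $n_\tau^\kappa(y)$ be the largest number of intersection points with $D$ among the triangles transverse to $D$ whose vertices are within $\kappa$ of those of $y\tau$. Otherwise put $n_\tau^\kappa(y)=0$. These functions are uniformly bounded. For almost every $y$ they are at most $\#(y\tau\cap D)$ once $\kappa$ is small. We can thus fix $\kappa<\kappa_0$ with
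\begin{equation}\label{crofton}
\int_Xn_\tau^\kappa\,dm\leqslant C\delta\quad\text{for all }\tau .
\end{equation}

For each vertex $v$ of $S$, choose a generic finite $\kappa/4$-dense subset $\mathcal N_v$ of $\{h\leqslant2T\}$. Call a geodesic edge or triangle in $M$ \emph{standard} if it has diameter at most $1$ and its vertices lie in distinct sets $\mathcal N_v$. There are finitely many of them. The standard edges miss $D$. The standard triangles meet $D$ transversally, in a finite set $E$ of embedded points.

Choose a regular neighbourhood $\nu(D)$, vertical in the cusps. We take it so thin that it misses the standard edges, and meets the standard triangles only in small discs around $E$, each isotopic to a normal disc. Put
\[
V=\{h\leqslant10T\}\setminus\operatorname{int}\nu(D).
\]
This is a Stein domain in which the normal circles over $E$ are Legendrian, with the product framing.

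Let $Y_\infty$ be the part of $\partial V$ at height $10T$. Vertical projection identifies it with the exterior of a fixed polygonal graph in the flat cusp sections. Triangulate it by flat simplices. By Proposition~\ref{model}(3), we can arrange that $Y_\infty$, as a triangulated contact manifold, is independent of $T$, of $E$ and of the thickness of $\nu(D)$. Extend the triangulation to $\partial V$, with the normal circles over $E$ in the $1$-skeleton.

Call a point \emph{high} if $h\geqslant T/3$. Call an edge \emph{high} if both its ends are high, and \emph{low} otherwise. Join each point of each $\mathcal N_v$ to $\partial V$ by a polygonal arc in $V$, vertical if the point is high. For each standard edge choose a \emph{fin}. This is a piecewise geodesic map of a square into $V$ whose sides are the edge, the two arcs from its ends, and a path in $\partial V$. Fins exist because $V$ has no handles of index greater than $2$, so that $\pi_1(V,\partial V)=0$. We choose them to avoid the normal circles over $E$.

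For a high edge, we take as fin the vertical strip above it. This strip is planar and has diameter at most $C$. Its upper side projects to a Euclidean segment of length at most $CT$, and so crosses at most $C_MT$ tetrahedra of $Y_\infty$.

Finally, fix $r$ much larger than the sizes of the fins, the sizes of the tetrahedra, and the constant $r_V$ of Proposition~\ref{local}.

\subsection{A finite model}

Let $\varepsilon>0$ be small, and in particular much smaller than $\kappa$. Let $S_0$ be the covering of $S$ with deck group $H/H_0$. By F{\o}lner's criterion, $S_0$ contains a finite union of cells $R$ which consists of $n$ lifts of each cell of $S$, for some $n$, and has at most $\varepsilon n$ boundary edges. Since $S_0$ is connected and non-compact, $R$ has no closed component.

The compact set $R\subset H_0\backslash\HH$ lifts to $F\backslash\HH$ for some finitely generated subgroup $F<H_0$, and $F$ is free. Choose a lift to $\HH$ of each cell of this copy of $R$. Let $K$ be a ball containing the $2r$-neighbourhoods of the chosen cells, and apply Proposition~\ref{leaves}. The map $f\colon U\to M$ is an orientation-preserving immersion, and we give $U$ the hyperbolic metric pulled back by $f$.

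The preimage of $R$ in $N_\Omega$ is an embedded surface with $nd$ lifts $[\omega,\sigma]$ of each cell of $S$. Keep those with $\omega\in\Omega_0$ on which $h\circ f\leqslant T$. Move each vertex lying over $v$ by at most $\kappa/4$ to a point of $f^{-1}(\mathcal N_v)$, and straighten the triangles. Call the result $\Sigma\subset U$.

Locally, $\Sigma$ is a perturbation of size less than $\kappa$ of part of the preimage of $S$ in $\HH$. So it is embedded and locally flat, and its cells have the same numbers $\mu(\sigma)$. Every unit ball of $U$ meets at most $C$ of its triangles. These triangles project to standard triangles, and $\Sigma$ has no closed component.

Let $p$ be the number of points of $\Sigma\cap f^{-1}(D)$. Let $b_h$ and $b_l$ be the numbers of high and low edges in $\partial\Sigma$.

\begin{lem}\label{counts}
We have $p\leqslant C\delta\,nd$, $\ b_h\leqslant CT^{-3}nd$, $\ b_l\leqslant C\varepsilon\,nd$ and
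\[
\sum_{\sigma\subset\Sigma}\mu(\sigma)\geqslant(\mu-C\varepsilon-CT^{-3})\,nd .
\]
\end{lem}

\begin{proof}
For one of the chosen triangles $\tau$, the copy indexed by $\omega$ contributes at most $n^\kappa_\tau(y)$ to $p$, for every $y\in X_\omega$. The sets $X_\omega$ are disjoint and have measure $1/(2d)$. So the copies of $\tau$ together contribute at most $2d\int n^\kappa_\tau\,dm$, and~\eqref{crofton} bounds $p$.

In the same way, \eqref{tail} shows that at most $CT^{-3}nd$ cells with $\omega\in\Omega_0$ reach height $T/4$. This bounds $b_h$, and also the number of cells discarded because of their height. At most $C\varepsilon nd$ cells are discarded because $\omega\notin\Omega_0$. The last inequality now follows from~\eqref{sum}. A low boundary edge either lies over $\partial R$ or borders a cell with $\omega\notin\Omega_0$, which bounds $b_l$.
\end{proof}

\subsection{Extension to the boundary}

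\begin{lem}\label{estimate}
We have
\[
\sum_{\sigma\subset\Sigma}\mu(\sigma)\leqslant p+C_MT\,b_h+C_T\,b_l .
\]
\end{lem}

\begin{proof}
By the choice of $r$, the fins of the edges of $\partial\Sigma$ lift to $U$. They form collars of $\partial\Sigma$, ending on $f^{-1}(\partial V)$. Subdivide the fins once and put the new vertices in general position. We obtain a piecewise linear surface $\Sigma_1$ with $\chi(\Sigma_1)=\chi(\Sigma)$. It has transverse double points and possibly some vertices which are not locally flat. Its boundary is a polygonal link $L$.

A high fin consists of at most $C$ planar polygons. It meets at most $C$ triangles of $\Sigma$ and other high fins. A low fin consists of at most $C_T$ polygons, and meets at most $C_T$ others of any kind. Two polygons in general position have at most one isolated intersection point. Hence, with
\[
\beta=Cb_h+C_Tb_l ,
\]
there are at most $\beta$ double points.

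Displace the vertices of $\Sigma_1$ slightly. Use the vectors inherited from $S$ at the vertices of $\Sigma$, and generic vectors elsewhere, tangent to the boundary along $L$. This frames $L$. The intersections between a triangle of $\Sigma$ and a displaced triangle of $\Sigma$ are those counted by the numbers $\mu(\sigma)$, up to at most $C$ points for each boundary edge. The intersections involving a fin number at most $\beta$, after enlarging the constants. For this framing we therefore have
\begin{equation}\label{lower}
\Sigma_1\cdot\Sigma_1+\chi(\Sigma_1)\geqslant\sum_{\sigma\subset\Sigma}\mu(\sigma)-Cb_h-C_Tb_l .
\end{equation}

Replace each double point by an annulus. At each vertex which is not locally flat, replace the cone by a Seifert surface of its link. Such vertices lie on fins. Their valence is at most $C$, unless they lie on a low fin, in which case it is at most $C_T$. These changes preserve the relative homology class and lower $\chi$ by at most $Cb_h+C_Tb_l$. We obtain an embedded surface without closed components.

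Next remove the $p$ discs in which this surface meets $f^{-1}(\nu(D))$, having isotoped them to normal discs over $E$. The new boundary circles are Legendrian. Their contact framing is the product framing, so the self-intersection number is unchanged, while $\chi$ drops by $p$.

It remains to make $L$ Legendrian. We apply Lemma~\ref{legendrian} to the lifted triangulation, and the isotopy misses the circles just created. Consider first the tetrahedra met by high fins only. They lie over $Y_\infty$, and there are at most $C_MTb_h$ of them. The high edges whose fins meet a given one lie within distance $C_M$ of it, so it contains at most $C_M$ segments. Since $Y_\infty$ does not depend on $T$, these tetrahedra cost at most $C_MTb_h$ twists in total. At most $C_Tb_l$ tetrahedra are met by a low fin. Each contains at most $C_T$ segments, so together they cost at most $C_Tb_l$ twists.

We have obtained a properly embedded surface $\Sigma_2\subset f^{-1}(V)$ with Legendrian boundary. By~\eqref{lower},
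\[
\Sigma_2\cdot\Sigma_2+\chi(\Sigma_2)\geqslant\sum_{\sigma\subset\Sigma}\mu(\sigma)-p-C_MTb_h-C_Tb_l .
\]
The set $U$ contains the closed $r$-neighbourhood of $\Sigma$, and this neighbourhood is compact. Thus the path-lifting hypothesis of Proposition~\ref{local} holds, and the left-hand side is at most zero.
\end{proof}

\subsection{The main theorem}

The two lemmas now combine to give the result.

\begin{thm}\label{main}
Let $N$ be a complete oriented hyperbolic $4$-manifold, and let $S\subset N$ be a smoothly embedded closed connected oriented surface of genus $g\geqslant1$. Suppose that the image of $\pi_1(S)$ in $\pi_1(N)$ has a locally free normal subgroup with amenable quotient. Then
\[
|S\cdot S|\leqslant2g-2 .
\]
The hypothesis holds in particular if $\pi_1(S)\to\pi_1(N)$ is injective.
\end{thm}

\begin{proof}
Insert Lemma~\ref{counts} into Lemma~\ref{estimate} and divide by $nd$. We get
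\[
\mu\leqslant C\delta+C_MT^{-2}+C_T\varepsilon .
\]
The constant $C_T$ was fixed in Subsection~\ref{preparation}, before $\varepsilon$ was chosen. Let first $\varepsilon\to0$, then $T\to\infty$, and then $\delta\to0$. This gives $\mu\leqslant0$, which is the inequality.

For the last assertion, a subgroup of infinite index in a surface group is free. So we may take as $H_0$ the kernel of any epimorphism $\pi_1(S)\to\mathbb Z$.
\end{proof}

\section{Applications}\label{applications}

The first application is the conjecture of Gromov, Lawson and Thurston.

\begin{cor}
Let $N$ be the total space of a smooth oriented plane bundle with Euler number $e$ over a closed oriented surface of genus $g\geqslant2$. If $N$ admits a complete hyperbolic metric, then $|e|\leqslant2g-2$.
\end{cor}

\begin{proof}
The zero section is embedded and incompressible, and its self-intersection number is $e$.
\end{proof}

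A second application concerns hyperbolic manifolds which are only homotopy equivalent to a surface. The group-theoretic hypothesis of Theorem~\ref{main} passes to subgroups. These manifolds therefore obey the adjunction inequality for all surfaces, compressible or not.

\begin{cor}
Let $N$ be a complete oriented hyperbolic $4$-manifold whose fundamental group is that of a closed oriented surface. Then every smoothly embedded closed connected oriented surface $S\subset N$ of genus $g\geqslant1$ satisfies $|S\cdot S|\leqslant2g-2$.
\end{cor}

\begin{ex}
Suppose that such an $N$ contains a piecewise linear surface of genus $g\geqslant1$ and self-intersection number $e$. Assume that it is locally flat except at one point, where it is the cone on a knot $J$. Replacing the cone by a surface of least genus $g_4(J)$ in the $4$-ball gives $|e|\leqslant2g-2+2g_4(J)$.
\end{ex}

Lastly, Theorem~\ref{main} applies to incompressible surfaces in every closed hyperbolic $4$-manifold. This includes the examples of Agol and Lin~\cite{AL}, whose own Seiberg--Witten invariants vanish. Thus this part of the adjunction inequality holds throughout hyperbolic geometry, whatever the invariants of the ambient manifold may be.

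\begin{rem}
We do not determine which Euler numbers in the allowed range occur. Nor do we treat compressible surfaces which carry the whole fundamental group of a closed hyperbolic $4$-manifold. The hypothesis on $H$ enters only through the construction of the finite model, and we do not know whether it can be removed.
\end{rem}

\end{document}
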